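\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\K}{\Bbbk}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cc}{\mathfrak c}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
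\newenvironment{recall}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\begin{document}
\sloppy
\title{Nested punctual schemes on singular surfaces and components of the Hilbert scheme of points of $\A^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract:}
The Hilbert scheme of points of $\A^3$ has been known to be reducible since 1972, but little is known about its extra components. We prove that every variety over $\overline\QQ$ is dominated by a component. In particular there are irrational components, which answers a question of Farkas, Pandharipande and Sammartano. We also prove that, for every prime $p$, some finite subschemes of $\A^3$ in characteristic $p$ do not lift to characteristic zero. Both results hold for triples of commuting matrices, and both fail in dimension two. The proofs use nested pairs of punctual schemes on a singular surface to build finite schemes whose deformations force the surface to deform equisingularly.

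\tableofcontents

\section{Introduction}

Let $\HH^{[n]}$ be the Hilbert scheme over $\ZZ$ of subschemes of length $n$ of $\A^3$, and let $\CC_d(M_n)$ be the scheme of $d$-tuples of commuting $n\times n$ matrices. Irreducible components are always given their reduced structure.

In dimension two, the Hilbert scheme of points is smooth and irreducible \cite{Fo}, and the commuting variety is irreducible \cite{Ge}. Extra components appear when one adds structure. Bulois and Evain \cite{BE} found them for nested pairs of punctual schemes in the plane, and studied them through the dictionary with commuting matrices. They also appear when one adds a third variable, by results of Iarrobino \cite{Ia1} for $\HH^{[n]}$ and of Guralnick \cite{Gu} for $\CC_3(M_n)$. These two proofs exhibit a family which is too large to lie in the main component. They bound the dimension of a component containing the family, but say nothing else about it. We refer to \cite[\S 2.1]{Je2} for a survey.

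Much more is known in high dimension. Following Vakil \cite{Va}, Jelisiejew \cite{Je1} proved Murphy's law up to retraction for the Hilbert scheme of points of $\A^{16}$. He obtained in this way the first finite schemes which do not lift to characteristic zero; see \cite{La} for earlier results over a fixed base ring. Farkas, Pandharipande and Sammartano \cite{FPS} used his construction to find irrational components for $\A^d$ with $d\geq 12$. They asked whether such components exist for $\A^3$ \cite[\S 5]{FPS}. Both \cite{Je1} and \cite{FPS} control deformations by a condition on the tangent space, the triviality of negative tangents. No nonreduced subscheme of $\A^3$ is known to satisfy it.

This paper settles the questions of rationality and of liftability in dimension three.

\begin{recall}{Theorem \ref{thmdom}}
Every finitely generated field of characteristic zero embeds in the function field of an irreducible component of $\HH^{[n]}_\QQ$, for some $n$. Hence every irreducible variety over $\overline\QQ$ is dominated by an irreducible component of $\HH^{[n]}_{\overline\QQ}$, for some $n$.
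\end{recall}

\begin{recall}{Corollary \ref{corirr}}
As $n$ varies, the schemes $\HH^{[n]}_{\overline\QQ}$ have components which are not rationally connected. The dimensions of the maximal rationally connected quotients of the components are unbounded, and so are their degrees of irrationality. The group $\mathrm{Gal}(\overline\QQ/\QQ)$ acts faithfully on the set of all components.
\end{recall}

\begin{recall}{Theorem \ref{thmlift}}
For every prime $p$, some $\HH^{[n]}$ has an irreducible component lying entirely in characteristic $p$. There is a finite local algebra $\overline\FF_p[x,y,z]/I$ which has no finite flat lifting to any local domain of characteristic zero.
\end{recall}

Both theorems extend to $\A^d$ and to $\CC_d(M_n)$ for all $d\geq3$ (Corollary \ref{corcomm}). They follow from a rigidity statement, Theorem \ref{thmequi}. To a configuration of points and lines we attach a surface singularity $X\subset\A^3$, whose resolution displays the configuration. We then construct a punctual scheme $Z\subset X$ such that every deformation of $X$ to characteristic zero which contains a deformation of $Z$ is equisingular.

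The scheme $Z$ is the smaller member of a nested pair $Z\subset W$. Here $W$ is cut out on $X$ by a curve $\Lambda$, and $Z$ is defined by the annihilator of $h$, where $g,h\in\OO_W$ satisfy $gh=0$. Every deformation of $Z\subset X$ extends to $(\Lambda,W,g,h)$. We bound the number of moduli of the triples $(W,g,h)$ on an arbitrary surface in terms of the discrepancies met by the branches of $\Lambda$. Our family attains this bound up to lower order terms, and a less singular surface has no room for it.

Several ingredients have a history. Encoding equations by incidences goes back to von Staudt and Mn\"ev, and blow-ups of configurations are used to produce pathologies in \cite{Va} and \cite{AZ}. Large families of finite subschemes at a singular point of high multiplicity appear in \cite{MP} and \cite{GL}. Lemma \ref{lmindex} is a local form of the known formula $\chi(N_C)=4\deg C$ for space curves. The use of the conductor in Proposition \ref{proppairs} comes from the theory of equigeneric deformations of plane curves \cite{DH}.

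\section{Singular surfaces attached to configurations}
\label{secsurf}

In this section we encode a ring in a sequence of blow-ups of $\A^3$, and we choose a surface resolved by this sequence.

We fix an algebraically closed field $k_0$, of any characteristic, and an algebraically closed extension $\K$ of infinite transcendence degree. Lengths are denoted by $\ell$. The letter $A$ always denotes a complete discrete valuation ring \emph{of characteristic zero} whose residue field is an algebraically closed extension of $\K$. We write $\varpi$ for a uniformizer. A \emph{lifting} of a $\K$-scheme is a flat $A$-scheme whose special fiber is the given scheme, with scalars extended. Liftings of finite schemes are required to be finite over $A$. To \emph{enlarge} $A$ is to replace it by a ring of the same kind which dominates it.

Let $\Theta\subset k_0$ be a finite set containing $0$ and $1$. Consider in $\PP^2$ the points $(a:b:1)$, $(1:a:0)$ and $(0:1:0)$, with $a,b\in\Theta$. The \emph{marked lines} are the lines joining two of them. The \emph{marked points} are the points which lie on at least two marked lines.

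\begin{lm}\label{lmstaudt}
Let $R$ be a finitely generated subring of $k_0$. One can choose $\Theta$, containing generators of $R$, with the following property. Suppose that the marked points and lines are lifted to $\PP^2_A$, preserving incidences. Normalize the coordinates so that the lifts of $(1:0:0)$, $(0:1:0)$, $(0:0:1)$, $(1:1:1)$ are standard, and let $(\wt a:0:1)$ be the lift of $(a:0:1)$. Then $a\mapsto\wt a$, on the generators, defines a homomorphism $R\to A$ lifting the inclusion $R\subset k_0$.
\end{lm}

\begin{proof}
A lifted line is determined by two of its lifted points. Using the horizontal lines, the vertical lines and the diagonal, we see that $(a:b:1)$ lifts to $(\wt a:\wt b:1)$, with $\wt0=0$ and $\wt1=1$. The line through $(0:0:1)$ and $(1:a:1)$ shows that $(1:a:0)$ lifts to $(1:\wt a:0)$. If $a,b,c,ab+c\in\Theta$, the points $(0:c:1)$, $(1:a:0)$ and $(b:ab+c:1)$ are collinear, so $\wt{ab+c}=\wt a\,\wt b+\wt c$.

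Write the relations of $R$ as equalities between polynomials in the generators with nonnegative integer coefficients. It suffices to put in $\Theta$ all the intermediate results of an evaluation of these polynomials.
\end{proof}

Let $P_0=\A^3$ and let $C_0$ be the origin. We identify the exceptional divisor of its blow-up $P_1$ with $\PP^2$. We then blow up the marked points one at a time, and after them the strict transforms of the marked lines, which are now disjoint. This gives a tower
\[P_s\to\dots\to P_1\to P_0,\qquad P_{i+1}=\mathrm{Bl}_{C_i}P_i,\]
with composite $\pi$. Put $a_i=2$ if $C_i$ is a point and $a_i=1$ if it is a curve. We denote by $E_i$ the exceptional divisor above $C_i$, as well as its total transforms, and by $F_i$ its strict transform in $P_s$. On $P_s$ we have $E_i=F_i$ for $i\geq1$ and $E_0=\sum_{i\geq0}F_i$, a divisor with simple normal crossings. The relative canonical divisor of $P_i\to\A^3$ is
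\[K_i=\sum_{j<i}a_jE_j.\]
The words ample and nef are meant relative to $\A^3$.

\begin{lm}\label{lmnum}
Put $e_s=2$. There are positive integers $e_i,b_i$, for $0\leq i<s$, such that the following holds with $B=\sum b_iE_i$ and $\beta_i=B^2\cdot E_i$.
\begin{itemize}
\item[(i)] The divisors $-\sum e_iE_i$ and $-B$ are very ample. The ideal $\bb=\pi_*\OO(-B)$ satisfies $\bb^j=\pi_*\OO(-jB)$ for all $j\geq0$.
\item[(ii)] We have $e_i\geq10e_{i+1}$, and $\rho K_i-\sum_{j<i}e_jE_j$ is nef on $P_i$ for $0\leq\rho\leq e_i$.
\item[(iii)] We have $\beta_i>2e_i\sum_{j>i}\beta_j$.
\end{itemize}
\end{lm}

\begin{proof}
Choose positive rational numbers $e_0,\dots,e_{s-1}$ in turn. If $-\sum_{j<i}e_jE_j$ is ample on $P_i$ and $e_i$ is small enough, the nefness in (ii) holds, and $-\sum_{j\leq i}e_jE_j$ is ample on $P_{i+1}$. Then multiply these numbers by a large and divisible integer.

Choose the $b_i$ in the same way. At step $i$, the numbers $(\sum_{l\leq i}b_lE_l)^2\cdot E_j$ depend continuously on $b_i$. For $j=i$ the number is positive for small $b_i>0$ by ampleness, and it vanishes for $b_i=0$ by the projection formula. So a small $b_i$ preserves the strict inequalities (iii) obtained at the previous steps. A suitable multiple of $B$ satisfies (i).
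\end{proof}

By Bertini's theorem, $\OO(-\sum e_iE_i)$ has a section whose divisor $X_s$ is smooth and has simple normal crossings with $\sum F_i$. This section is a polynomial $f\in k_0[x,y,z]$. The surface $X=\{f=0\}$ is singular only at the origin. Its strict transform $X_i\subset P_i$ is its total transform minus $\sum_{j<i}e_jE_j$.

\begin{lm}\label{lmX}
For $0\leq i<s$, the log canonical threshold of $(P_i,X_i)$ is at least $(a_i+1)/e_i$. Every point of $X_{i+1}$, hence every point of $X_i\setminus C_i$, has multiplicity at most $3e_i/20$.
\end{lm}

\begin{proof}
The threshold is computed on the log resolution $P_s\to P_i$, in any characteristic \cite[\S2.1]{Ko}. The divisor $X_s$ contributes the ratio $1$. For $i\geq1$, the divisor $F_j$ with $j\geq i$ contributes $(a_j+1)/e_j$. For $i=0$, the ratios are $3/e_0$ and $(3+a_j)/(e_0+e_j)$ for $j\geq1$. In both cases $F_i$ gives the minimum.

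The blow-up of a point has log discrepancy $3$. So the multiplicities of $X_{i+1}$ are at most $3e_{i+1}/2\leq3e_i/20$. This also holds for the smooth surface $X_s$.
\end{proof}

\section{Hilbert schemes and nested pairs}
\label{secnested}

We now describe a kind of nested pair $Z\subset W$ on $X$ in which the larger scheme follows every deformation of the smaller one.

Let $\Lambda\subset\A^3_\K$ be a reduced curve through the origin, with no component in $X$. By the Hilbert--Burch theorem, its ideal is generated near the origin by the ideal $I_r(M)$ of maximal minors of an $r\times(r+1)$ matrix $M$ of polynomials. Let $W$ be the part of $X\cap\Lambda$ supported at the origin. Let $g,h\in\OO_W$ satisfy $gh=0$ and $h\neq0$. Let $Z\subset W$ be the subscheme defined by the annihilator of $h$.

\begin{prop}\label{proplift}
Let $\wt Z\subset\A^3_A$ be a lifting of $Z$, and let $\wt f$ be a polynomial which lifts $f$ and vanishes on $\wt Z$. There is a matrix of polynomials $\wt M$ lifting $M$ such that
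\[\wt W=\Spec A[[x,y,z]]/(\wt f,I_r(\wt M))\]
is a lifting of $W$, and such that $g,h$ have lifts $\wt g,\wt h\in\OO_{\wt W}$ with $\wt g\wt h=0$.
\end{prop}

\begin{proof}
Put $\OO=A[[x,y,z]]$. For any lift $\wt M$, take the tensor product of its Hilbert--Burch complex with the Koszul complex of $\wt f$. This complex reduces modulo $\varpi$ to a free resolution of $\OO_W$. So it is a resolution, $\wt W$ is finite and flat over $A$, and duality gives
\begin{equation}\label{eqdual}
\Hom_A(\OO_{\wt W},A)\cong\Ext^3_\OO(\OO_{\wt W},\OO)\cong\Coker(\wt M)\otimes\OO/(\wt f).
\end{equation}
The same description holds over the residue field.

Multiplication by $h$ embeds $\OO_Z$ in $\OO_W$. Dualizing, we get a surjection $\K[x,y,z]^r\to\Hom_\K(\OO_Z,\K)$ which kills the columns of $M$. Lift it to a map $A[x,y,z]^r\to\Hom_A(\OO_{\wt Z},A)$. This map is surjective by Nakayama's lemma, and its target is flat over $A$. So the columns of $M$ lift to elements of its kernel, and we take these as the columns of $\wt M$.

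Since $\wt f$ vanishes on $\wt Z$, formula \eqref{eqdual} now gives an $\OO$-linear map $\Hom_A(\OO_{\wt W},A)\to\Hom_A(\OO_{\wt Z},A)$. Let $\wt h$ be the image of $1$ under the dual map $\OO_{\wt Z}\to\OO_{\wt W}$. After multiplication by a unit, $\wt h$ lifts $h$. It is killed by the ideal of $\wt Z$, and this ideal contains a lift of $g$ by flatness.
\end{proof}

The triples $(W,g,h)$, with $W$ of length $w$ and $g,h\in\OO_W$, are the points of a vector bundle over $\HH^{[w]}$. We count their moduli by transcendence degrees. If $\xi$ is a field-valued point of a scheme of finite type over a field $k$, we let $\td_k\xi$ be the transcendence degree of its residue field over $k$. This is the dimension of its closure.

\begin{lm}\label{lmtd}
Let $\wt\xi$ be an $A$-point of a scheme of finite type over $\ZZ$, lifting a $\K$-point $\xi$. Then its generic point satisfies $\td_\QQ\wt\xi\geq\td_{k_0}\xi$.
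\end{lm}

\begin{proof}
In an affine chart, choose $\td_{k_0}\xi$ coordinates whose values at $\xi$ are algebraically independent over $k_0$. A relation between their values at $\wt\xi$ could be taken with coprime integer coefficients. It would reduce to a nontrivial relation at $\xi$.
\end{proof}

\section{Technical lemmas on curves and valuations}

This section gathers three tools: derivations, an index formula for the normal module of a curve, and the semicontinuity of log canonical thresholds.

Let $k\subset\Omega$ be fields, with $k$ algebraically closed, and let $\xi$ be an $\Omega$-point of a $k$-scheme of finite type. Each $k$-derivation $\partial$ of $\Omega$ defines a tangent vector $\partial\xi$. These vectors form a space of dimension at most $\td_k\xi$, with equality in characteristic zero.

We let $\partial$ act on polynomials and power series through their coefficients. For a subscheme $V$ with ideal $I_V$, the map $\psi\mapsto\partial\psi\bmod I_V$ is an element $\partial V$ of $\Hom(I_V,\OO_V)$. When $V$ is finite, this is the tangent vector to the Hilbert scheme defined by $\partial$.

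Let $\Lambda\subset\Spec\Omega[[x,y,z]]$ be a reduced curve whose branches are defined over $\Omega$. We write each branch as a primitive parametrization $\gamma(t)$, and we put $\gamma'=d\gamma/dt$. The normal module $N=\Hom(I_\Lambda,\OO_\Lambda)$ is a lattice in the space
\[\bigoplus_\gamma\Omega((t))^3/\langle\gamma'\rangle\]
of meromorphic normal fields. Applying $\partial$ to the identities $\psi(\gamma(t))=0$, for $\psi\in I_\Lambda$, we find
\begin{equation}\label{eqKS}
\partial\Lambda=(-\partial\gamma)_\gamma.
\end{equation}
If $W$ is a finite scheme cut out on $\Lambda$ by one equation $\phi$, then
\begin{equation}\label{eqNf}
\ell(N/\phi N)=2\ell(W),\qquad N/\phi N\subset\Hom(I_\Lambda,\OO_W).
\end{equation}
The equality holds because $N$ is torsion free of rank two, and the inclusion follows from the left exactness of $\Hom$. For a second lattice $L$, put $[N:L]=\ell(N/N\cap L)-\ell(L/N\cap L)$.

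\begin{lm}\label{lmindex}
Let $\Omega$ be algebraically closed, of any characteristic. Let $L=\bigoplus L_\gamma$, where $L_\gamma$ is the free $\Omega[[t]]$-module with basis the classes of two vectors $u_\gamma,v_\gamma$. Then
\[[N:L]=\sum_\gamma\ord_t\det(\gamma',u_\gamma,v_\gamma).\]
\end{lm}

\begin{proof}
Choose linear coordinates such that $dx/dt\neq0$ on every branch. Then $\OO_\Lambda$ is free of some rank $d$ over $\Omega[[x]]$, and generically \'etale. So $\Lambda$ is an arc in the smooth Hilbert scheme of $d$ points of the $(y,z)$-plane, and $N$ is the pull-back of the tangent bundle.

The form $\sum dy_j\wedge dz_j$ extends to a nondegenerate $2$-form on this Hilbert scheme \cite{Be}. This holds in every characteristic. Indeed, it suffices to check it in codimension one, which reduces to $d=2$ by the dimension of the punctual Hilbert schemes \cite{Ia2}. In the chart of the ideals $(y^2-\sigma y+\tau,\ z-a-by)$, the form is $d\sigma\wedge(da+\sigma\,db)-d\tau\wedge db$.

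Represent normal fields by vectors $(0,u_1,u_2)$. By the above, $N$ is its own dual over $\Omega[[x]]$ for the pairing $\Tr(u_1v_2-u_2v_1)$. The different of $\Omega[[t]]$ over $\Omega[[x]]$ is generated by $dx/dt$. So the dual of $L$ is $L^\perp=\bigoplus\det(\gamma',u_\gamma,v_\gamma)^{-1}L_\gamma$. Self-duality gives $[L^\perp:N]=[N:L]$, hence $2[N:L]=[L^\perp:L]$. This is the stated formula.
\end{proof}

By a divisorial valuation we mean a positive integer multiple $v=q\ord_F$ of the order along a prime divisor on a birational model of a smooth threefold. Its log discrepancy is $\alpha(v)=q(1+\ord_FK)$, where $K$ is the relative canonical divisor. Let $C$ be the center of $v$. We use two standard facts in characteristic zero. First, $\alpha(v)\geq\codim C$, with equality only if $v$ is the order of vanishing along $C$. Second, $v(S)\leq\alpha(v)\mult_CS$ for every effective divisor $S$.

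\begin{lm}\label{lmlct}
Let $\wt S$ be an effective relative Cartier divisor in a smooth $A$-scheme of relative dimension three. Suppose that its special fiber has log canonical threshold at least $c$. Let $v$ be a divisorial valuation on the geometric generic fiber, whose center contains a point which specializes to the special fiber. Then $c\,v(\wt S)\leq\alpha(v)$.
\end{lm}

\begin{proof}
We may assume that $j+1=v(\wt S)$ is positive. By \cite[Theorem B]{Zh}, which is valid in any characteristic, the scheme of $j$-jets of the special fiber of $\wt S$ has dimension at most $(3-c)(j+1)$.

By \cite{ELM} or \cite[Theorem A]{Zh}, $v$ is the valuation of an irreducible cylinder of arcs of codimension $\alpha(v)$. So the scheme of $j$-jets of the geometric generic fiber of $\wt S$ has a component of dimension at least $3(j+1)-\alpha(v)$ whose image contains the generic point of the center of $v$. This component is stable under rescaling of jets, so it contains the constant jets at all points of the center. We conclude by semicontinuity of the fiber dimension for the relative jet scheme.
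\end{proof}

\section{General upper bounds for the dimension}
\label{secupper}

Here we bound the number of moduli of the triples $(W,g,h)$ at one point of an arbitrary surface. Throughout the section, $k_1\subset\Omega$ are algebraically closed fields of characteristic zero, and $S=\{\phi=0\}\subset\A^3$ is a surface defined over $k_1$.

We first bound the moduli of $W$. Let $Y\to\A^3$ be a log resolution of $S$ over $k_1$ which is an isomorphism outside $S$. Let $D$ be the reduced inverse image of $S$, and let $K_Y$ be the relative canonical divisor. For a divisor $G$ on a birational model and a branch $\gamma$, we write $G\cdot\gamma$ for the order of $G$ along the lift of $\gamma$.

\begin{prop}\label{propW}
Let $o$ be an isolated singular point of $S$. Let $M=M_0+\phi\cdot(t_{jl})$, where $M_0$ is an $r\times(r+1)$ matrix over $\Omega[x,y,z]$, and where the $t_{jl}\in\Omega$ are algebraically independent over the field generated by $k_1$ and the coefficients of $M_0$. Suppose that $I_r(M)$ defines at $o$ a reduced curve germ $\Lambda$ with no branch in $S$. Let $W=S\cap\Lambda$ and $w=\ell(W)$. Then
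\[\td_{k_1}W\leq2w-\sum_\gamma\bigl((K_Y+D)\cdot\gamma-1\bigr),\]
where $\gamma$ runs over the branches of $\Lambda$.
\end{prop}

\begin{proof}
The point $o$ is defined over $k_1$, and we take it as the origin. Let $L_\gamma$ be the image of $\gamma^*T_Y(-\log D)$ in the normal space of $\gamma$, and put $L=\bigoplus L_\gamma$.

The lift of $\gamma$ meets some component $\{\zeta=0\}$ of $D$. Since the characteristic is zero, $t(\zeta\circ\gamma)'/(\zeta\circ\gamma)$ is a unit. So $t\gamma'$ is part of a basis of $\gamma^*T_Y(-\log D)$. The determinant of the map from $T_Y(-\log D)$ to the pull-back of $T_{\A^3}$ has divisor $K_Y+D$. Lemma \ref{lmindex} therefore gives
\[[N:L]=\sum_\gamma\bigl((K_Y+D)\cdot\gamma-1\bigr).\]

Let $\partial$ be a $k_1$-derivation of $\Omega$. It does not lower the order of a power series. As $(Y,D)$ is defined over $k_1$, it follows that $\partial\gamma$ is a section of $\gamma^*T_Y(-\log D)$. By \eqref{eqKS}, we get $\partial\Lambda\in N\cap L$.

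Every first order deformation of $\Lambda$ comes from a deformation of $M$ \cite[\S8]{Ha}. So $N$ is generated by the classes $\nu_{jl}$ obtained by adding a constant to one entry of $M$. For $\partial=\partial/\partial t_{jl}$ we have $\partial\Lambda=\phi\,\nu_{jl}$. Hence $\phi N\subset N\cap L$.

Finally $\partial\phi=0$, so $\partial W$ is determined by the class of $\partial\Lambda$ in $N/\phi N$. Using \eqref{eqNf}, we obtain
\[\td_{k_1}W\leq\ell\bigl((N\cap L)/\phi N\bigr)=2w-\ell(N/N\cap L)\leq2w-[N:L].\qedhere\]
\end{proof}

We now fix $W$ and bound the moduli of $(g,h)$.

\begin{prop}\label{proppairs}
Let $W\subset S_\Omega$ be a scheme of length $w$ supported at an isolated singular point $o$. Let $u$ be a polynomial vanishing on $W$ such that $c=\ell(\OO_{S,o}/(\phi_z,u))$ is finite, where $\phi_z=\partial\phi/\partial z$. Then
\[\dim\{(g,h)\in\OO_W^2\mid gh=0\}\leq\frac{3w+c}2.\]
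\end{prop}

\begin{proof}
Take $o$ as the origin. Let $(g,h)$ be a generic point of a component of this variety, with values in an algebraically closed field $\Omega'$ of infinite transcendence degree over $\Omega$. We work over $\Omega'$. If $g$ or $h$ is a unit, the other is zero and the dimension is at most $w$. So we assume that both vanish at $o$.

Let $T\subset\OO_W^2$ be the space of the vectors $(\partial g,\partial h)$, where $\partial$ runs over the $\Omega$-derivations of $\Omega'$. We must show that $\codim T\geq(w-c)/2$. Every $(a,b)\in T$ satisfies $ha+gb=0$, so
\begin{equation}\label{eqT1}
\codim T\geq w-\ell(\OO_W/(g,h)).
\end{equation}

Choose generators $u_j\in\Omega[x,y,z]$ of $I_W$, one of which is $u$. Lift $g$ and $h$ to polynomials, and add to each lift a linear combination of the $u_j$ with new, algebraically independent coefficients. We keep the names $g,h$ for the results. By Bertini's theorem, the formal germ $\Gamma=\{\phi=g=0\}$ at $o$ is a reduced curve, and $h$ vanishes on none of its branches. By semicontinuity, $\ell(\OO_\Gamma/\phi_z)\leq c$. We claim that
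\begin{equation}\label{eqT2}
\codim T\geq\ell(\OO_\Gamma/h)-c.
\end{equation}
Since $\ell(\OO_\Gamma/h)\geq\ell(\OO_W/(g,h))$, the sum of \eqref{eqT1} and \eqref{eqT2} proves the proposition.

Consider the submodule of $\widehat\OO_{S,o}^{\,2}$ generated by all the $(\partial g,\partial h)$. Differentiating with respect to the new coefficients shows that it contains $I_W\oplus I_W$. So its colength is at most $\codim T$. It is therefore enough to bound from below the colength of its image $\mathcal M$ in $\OO_\Gamma^2$.

Let $(a,b)=\sum c_j(\partial_jg,\partial_jh)$ be in $\mathcal M$. Along a branch $\gamma$ of $\Gamma$, put $\xi=\sum c_j(\gamma)\,\partial_j\gamma$. Applying the $\partial_j$ to $\gamma$, $\phi(\gamma)$, $g(\gamma)$ and $h(\gamma)$, we find
\begin{equation}\label{eqxi}
\begin{gathered}
\ord\xi\geq\ord\gamma,\qquad d\phi(\xi)=0,\qquad dg(\xi)=-a(\gamma),\\
\ord\bigl(b(\gamma)+dh(\xi)\bigr)\geq\ord h(\gamma).
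\end{gathered}
\end{equation}
Let $\overline\OO$ be the normalization of $\OO_\Gamma$, let $\cc$ be the conductor, and put $\delta=\ell(\overline\OO/\OO_\Gamma)$. The dualizing module of the complete intersection $\Gamma$ is generated by the form $\eta$ such that $\gamma'dt=(\nabla\phi\times\nabla g)\,\eta$. We have $\ell(\OO_\Gamma/\cc)=\delta$, and $\cc\,\eta$ is the module of regular forms on the normalization.

By \eqref{eqxi}, we have $(\gamma'\times\xi)\,dt=a\,\nabla\phi\,\eta$. The left side is regular, so $a\phi_z\in\cc$. Hence the first projection of $\mathcal M$ has colength at least
\[\ell(\OO_\Gamma/(\cc:\phi_z))=\delta-\ell(\OO_\Gamma/(\cc,\phi_z))\geq\delta-c.\]

Suppose now that $a=0$. Then $\xi$ is tangent to $\Gamma$, so $\xi=\theta\gamma'$, and $\ord\theta\geq1$ by \eqref{eqxi}. Thus $dh(\xi)=\theta\cdot(h\circ\gamma)'$ has order at least $\ord h(\gamma)$, and $b\in h\overline\OO$. So the kernel of the first projection has colength in $\OO_\Gamma$ at least
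\[\ell(\overline\OO/h\overline\OO)-\delta=\ell(\OO_\Gamma/h)-\delta.\]
Adding the two colengths gives \eqref{eqT2}.
\end{proof}

At a smooth point a simpler estimate is enough.

\begin{lm}\label{lmsmooth}
Let $W\subset S_\Omega$ be a scheme of length $w$ supported at one smooth point, and let $gh=0$ in $\OO_W$. Then $\td_{k_1}(W,g,h)\leq3w$.
\end{lm}

\begin{proof}
The support depends on $2$ parameters, and the punctual Hilbert scheme has dimension $w-1$ \cite{Br}. The equation $gh=0$ defines a proper closed subset of $\OO_W^2$, of dimension at most $2w-1$.
\end{proof}

\section{A large family of nested pairs}
\label{secfamily}

We return to the surface $X$ of Section \ref{secsurf}, and construct triples $(W,g,h)$ for which the preceding bounds are asymptotically sharp. They depend on a large integer $m$. The constants implied by $O(m)$ depend only on the data of Section \ref{secsurf}.

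For real $\tau\geq0$, the round-up $\lceil\tau B\rceil$ differs from $\lfloor\tau\rfloor B$ by one of finitely many divisors. Since $-B$ is ample, Riemann--Roch allows us to choose integers
\[d_i=2m^2\,B^2\cdot F_i+O(m)\]
such that $d_i\geq h^0(F_i,\OO(-\lceil\tau B\rceil))$ for all $0\leq\tau<2m$.

Put $(p,q)=(1,1)$ if $i=0$, put $(p,q)=(2,2)$ if $C_i$ is a marked point, and put $(p,q)=(1,2)$ if $C_i$ is a marked line. In suitable linear coordinates, depending on $i$, the functions $x,\ y/x^p,\ z/x^q$ are coordinates on $P_s$ at a general point of $F_i=\{x=0\}$. The coefficient of $F_i$ in $K_s$ is $p+q$. For each $i$, take $d_i$ curves
\[\gamma(t)=(t,\ t^p\psi_1(t),\ t^q\psi_2(t)),\qquad\deg\psi_1,\deg\psi_2\leq2e_0.\]
We choose all the coefficients of all these polynomials in $\K$, algebraically independent over $k_0$. The lifts of these $d_i$ curves meet $F_i$ transversally at $d_i$ generic points.

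Let $\Lambda$ be the union of all the curves, and let $W$ be the part of $X\cap\Lambda$ at the origin. We write $G\cdot\Lambda=\sum_\gamma G\cdot\gamma$, the orders being taken at $t=0$. Put
\begin{equation}\label{eqlambda}
\begin{gathered}
\lambda_i=E_i\cdot\Lambda=2m^2\beta_i+O(m),\\
\kappa=K_s\cdot\Lambda=\sum a_i\lambda_i,\qquad w=\ell(W)=\sum e_i\lambda_i.
\end{gathered}
\end{equation}

\begin{lm}\label{lmtdW}
We have $\td_{k_0}W\geq2w-\kappa$.
\end{lm}

\begin{proof}
Both $\Lambda$ and $W$ are defined over the purely transcendental extension of $k_0$ generated by the coefficients. Let $U\subset N$ be the span of the $\partial\Lambda$, where $\partial$ runs over the partial derivatives of this field. By \eqref{eqKS}, $U$ consists of the normal fields which have the form $(0,t^p\chi_1,t^q\chi_2)$ on each branch, with arbitrary polynomials $\chi_1,\chi_2$ of degree at most $2e_0$.

Let $L\subset N$ be the submodule generated by $U$. On each branch it has the basis $(0,t^p,0)$, $(0,0,t^q)$. So $\ell(N/L)=\kappa$ by Lemma \ref{lmindex}. The order of $f$ on each branch is at most $2e_0$, so $U+fL=L$. Hence the image of $U$ in $N/fN$ has codimension at most $\kappa$. By \eqref{eqNf}, the vectors $\partial W$ span a space of dimension at least $2w-\kappa$.
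\end{proof}

\begin{lm}\label{lmb}
We have $\ell(\bb^{2m}\OO_W)=O(m)$ and $\ell(\bb^m\OO_W)=\frac34w+O(m)$.
\end{lm}

\begin{proof}
Let $\psi\neq0$ be a polynomial vanishing on $\Lambda$. Let $\tau$ be the largest real number such that $\dv\psi\geq\tau B$ on $P_s$, and choose $F_i$ along which equality holds. Then $\psi$ induces a nonzero section of $\OO(-\lceil\tau B\rceil)$ on $F_i$, which vanishes at $d_i$ generic points. By the choice of $d_i$, we have $\tau\geq2m$. Thus $I_\Lambda\subset\bb^{2m}$, and $\OO_W/\bb^j\OO_W=\OO_X/\bb^j\OO_X$ for $j\leq2m$.

The multiplicity of the ideal $\bb\OO_X$ is $-B^2\cdot X_s=\sum e_i\beta_i$. So
\[\ell(\OO_X/\bb^j\OO_X)=\tfrac12j^2\sum e_i\beta_i+O(j).\]
By \eqref{eqlambda}, this is $w+O(m)$ for $j=2m$ and $\frac14w+O(m)$ for $j=m$.
\end{proof}

The surface $X$ is normal, so its local ring at the origin is a domain. We name the coordinates so that $f_z$ is not zero in this ring.

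\begin{prop}\label{propfamily}
For large $m$, there are $g,h\in\OO_W$ with $gh=0$, $h\neq0$ and
\[\td_{k_0}(W,g,h)\geq\tfrac72w-\kappa-O(m).\]
Moreover, some polynomial $u\in I_W$ satisfies $\ell(\K[[x,y,z]]/(f,f_z,u))=O(m)$.
\end{prop}

\begin{proof}
By Lemma \ref{lmb}, the condition $gh=0$ on pairs of elements of $\bb^m\OO_W$ amounts to $O(m)$ homogeneous equations. It defines a variety of dimension at least $\frac32w-O(m)$. Take $(g,h)$ in a component of maximal dimension, generic over the field of definition of $W$. Then $h\neq0$ for dimension reasons, and Lemma \ref{lmtdW} gives the inequality.

The ideal $\bb$ contains a fixed power of $(x,y,z)$, and $\bb^{2m}\OO_W$ has length $O(m)$. So $I_W$ contains $(x,y,z)^j$ for some $j=O(m)$. Take $u=l^j$, where $l$ is a fixed linear form such that $f,f_z,l$ is a system of parameters.
\end{proof}

From now on we fix such $g$ and $h$, and $Z\subset W$ is the subscheme defined by the annihilator of $h$.

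\section{Equisingularity of the liftings}

In this section we compare Proposition \ref{propfamily} with the bounds of Section \ref{secupper}, once for each blow-up of the tower.

Let $\Omega$ be an algebraic closure of the fraction field of $A$. Let $\wt f\in A[x,y,z]$ be a lift of $f$, and put $\wt X=\{\wt f=0\}$. We denote by $\Sigma$ the set of singular points of $\wt X_\Omega$ which specialize to the origin. The quotient of $A[[x,y,z]]$ by $\wt f$ and its partial derivatives is finite over $A$. So $\Sigma$ is finite and consists of isolated singular points.

\begin{thm}\label{thmequi}
For $m$ large enough, the following holds for every $A$, every lifting $\wt Z\subset\A^3_A$ of $Z$ and every lift $\wt f$ of $f$ which vanishes on $\wt Z$. After enlarging $A$, there is a tower $\wt P_0=\A^3_A$, $\wt P_{i+1}=\mathrm{Bl}_{\wt C_i}\wt P_i$, for $0\leq i<s$, with these properties.
\begin{enumerate}
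\item The center $\wt C_i$ is smooth and proper over $A$, and lifts $C_i$.
\item Let $\wt X_i\subset\wt P_i$ be the strict transform of $\wt X$. Then $\wt C_{i,\Omega}$ is the set of points above $\Sigma$ where $\wt X_{i,\Omega}$ has multiplicity at least $e_i$.
\item The images of $\wt C_1,\dots,\wt C_{s-1}$ in $\wt P_1$ are points and lines of the exceptional plane $\Pi\cong\PP^2_A$. They lift the marked points and lines, preserving incidences.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: reduction to bounded degree.}
Fix $d\geq\deg f$ such that the polynomials of degree at most $d$ span $k_0[[x,y,z]]/(f,f_x,f_y,f_z)$. Suppose that a lift of $f$ agrees modulo $\varpi^j$ with a polynomial of degree at most $d$, where $j\geq1$. A change of variables congruent to the identity modulo $\varpi^j$, followed by multiplication by a unit congruent to $1$ modulo $\varpi^j$, gives the same property modulo $\varpi^{j+1}$. The process converges in $A[[x,y,z]]$.

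Towers as in (1) correspond bijectively to the analogous towers over $\Spec A[[x,y,z]]$, because their centers lie above finite $A$-subschemes. So the statement is invariant under these formal changes of variables. We may therefore assume $\deg\wt f\leq d$. Let $k_1\subset\Omega$ be the algebraic closure of the field generated by the coefficients of $\wt f$. Its transcendence degree is at most $\binom{d+3}3$, which does not depend on $m$.

\medskip
\emph{Step 2: the lifted curve.}
Take $\wt M,\wt W,\wt g,\wt h$ as in Proposition \ref{proplift}. Enlarge $A$ so that it contains elements $t_{jl}$ which are algebraically independent over the previous ring, and add $\varpi\wt f\cdot(t_{jl})$ to $\wt M$. This changes neither $\wt W$ nor the reduction of $\wt M$.

The scheme $\wt\Lambda=\Spec A[[x,y,z]]/I_r(\wt M)$ is flat over $A$ with reduced special fiber, so it is reduced. As the characteristic is zero, $I_r(\wt M)$ defines a reduced curve germ at each point of $\wt W_\Omega$. Hence Proposition \ref{propW} applies at those of these points which lie in $\Sigma$. For a divisor $\wt G$, we write $\wt G\cdot\wt\Lambda_\Omega$ for the sum of the $\wt G\cdot\gamma$ over the branches at all points of $\wt W_\Omega$.

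Lift the polynomial $u$ of Proposition \ref{propfamily} to a polynomial $\wt u$ vanishing on $\wt W$. The algebra $A[[x,y,z]]/(\wt f,\wt f_z,\wt u)$ is free of rank $O(m)$. So the constants $c$ of Proposition \ref{proppairs}, at the various points, have sum $O(m)$.

\medskip
We now argue by induction. Suppose that the centers $\wt C_j$ with $j<i$ have been constructed. Then $\wt X_i$ is the total transform of $\wt X$ minus $\sum_{j<i}e_j\wt E_j$, and it lifts $X_i$. By (2), the threefold $\wt P_{i,\Omega}$ is defined over $k_1$. Write $a=a_i$ and $e=e_i$, and note that $e\geq20$. Steps 3 to 5 prove the following.

\begin{quote}
\textbf{Claim.} The surface $\wt X_{i,\Omega}$ has multiplicity at least $e$ along some irreducible subvariety of $\wt P_{i,\Omega}$ of codimension $a+1$ lying above $\Sigma$.
\end{quote}
Suppose that the claim is false, and put
\[\rho=\frac{e-1}a,\qquad\wt G=\wt K_i+\frac1\rho\wt X_i,\]
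where $\wt K_i$ is the relative canonical divisor of $\wt P_i\to\A^3_A$.

\medskip
\emph{Step 3: discrepancies.}
We show that every divisorial valuation $v$ on $\wt P_{i,\Omega}$ whose center $C$ lies above $\Sigma$ satisfies
\begin{equation}\label{eqcan}
v(\wt X_i)\leq\rho\,(\alpha-1),\qquad\text{where }\alpha=\alpha(v).
\end{equation}
If $C$ is a surface, it is exceptional and $v(\wt X_i)=0$. Otherwise $2\leq\codim C\leq\alpha$, and there are three cases.
\begin{itemize}
\item Suppose $\alpha\geq a+2$. Lemmas \ref{lmX} and \ref{lmlct} give
\[v(\wt X_i)\leq\frac{e\,\alpha}{a+1}\leq\frac{e(a+2)}{(a+1)^2}(\alpha-1)\leq\rho\,(\alpha-1).\]
The last inequality holds because $e\geq(a+1)^2$.
\item Suppose $\alpha=\codim C=a+1$. Then $v$ is the order along $C$. As the claim is false, $v(\wt X_i)\leq e-1=\rho\,(\alpha-1)$.
\item In the remaining case, $a=2$, the center $C$ is a complete curve, and $2\leq\alpha\leq3$. The curve $C$ specializes to a curve, which is not contained in the point $C_i$. By Lemma \ref{lmX} and semicontinuity, $\mult_C\wt X_i\leq3e/20$. So $v(\wt X_i)\leq9e/20\leq\rho$.
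\end{itemize}

\emph{Step 4: counting moduli.}
Choose a log resolution $(Y,D)$ of $\wt X_\Omega$ as in Section \ref{secupper} which dominates $\wt P_{i,\Omega}$. We also require that the inverse image of each point of $\Sigma$ be a union of components of $D$.

Let $\gamma$ be a branch of $\wt\Lambda_\Omega$ at a point of $\Sigma$. Give each component $D_j$ of $D$ met by $\gamma$ the weight $D_j\cdot\gamma$, and let $v$ be the corresponding monomial valuation. It is divisorial, and its center lies above $\Sigma$. We have $v(\wt X_i)=\wt X_i\cdot\gamma$, and the log discrepancy of $v$ over $\wt P_{i,\Omega}$ is $(K_Y+D-\wt K_i)\cdot\gamma$. So \eqref{eqcan} reads
\[(K_Y+D)\cdot\gamma-1\geq\wt G\cdot\gamma.\]

Let $o$ be a point of $\wt W_\Omega$, with local length $w_o$, and let $\xi_o$ be the part of $(\wt W,\wt g,\wt h)_\Omega$ supported at $o$. If $o\in\Sigma$, Propositions \ref{propW} and \ref{proppairs} give
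\[\td_{k_1}\xi_o\leq\tfrac72w_o-\sum_{\gamma\text{ at }o}\wt G\cdot\gamma+\tfrac12c_o,\]
where $c_o$ is the constant of Proposition \ref{proppairs}. If $o\notin\Sigma$, then $o$ is a smooth point of $\wt X_\Omega$ and the sum equals $w_o/\rho\leq w_o/2$. The same inequality then holds with $c_o=0$, by Lemma \ref{lmsmooth}. Summing over $o$ and using Steps 1 and 2, we get
\[\td_\QQ(\wt W,\wt g,\wt h)\leq\tfrac72w-\wt G\cdot\wt\Lambda_\Omega+O(m).\]
By Lemma \ref{lmtd} and Proposition \ref{propfamily}, it follows that
\begin{equation}\label{equp}
\wt G\cdot\wt\Lambda_\Omega\leq\kappa+O(m).
\end{equation}

\emph{Step 5: specialization.}
On the strict transform of the two-dimensional scheme $\wt\Lambda$ under $\wt P_i\to\A^3_A$, we compute the intersection number of $\wt G$ and $\dv\varpi$ in both orders \cite[Theorem 2.4 and \S20.1]{Fu}. The restriction of $\wt G$ is supported above $\wt W$, so its support is proper over $A$. Its vertical components are complete curves, on which $\dv\varpi$ has degree zero. Its horizontal components contribute $\wt G\cdot\wt\Lambda_\Omega$.

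On the other hand, $\dv\varpi$ is the sum of the strict transform of the germ of $\Lambda$ and of an effective cycle $\Delta$ above the origin. The special fiber $G=K_i+X_i/\rho$ of $\wt G$ is nef by Lemma \ref{lmnum}(ii). Therefore
\[\wt G\cdot\wt\Lambda_\Omega=G\cdot\Lambda+G\cdot\Delta\geq G\cdot\Lambda\geq\sum_{j<i}a_j\lambda_j+\frac{ae}{e-1}\lambda_i.\]
Comparing with \eqref{equp}, we find $\lambda_i\leq2e_i\sum_{j>i}\lambda_j+O(m)$. By \eqref{eqlambda} and Lemma \ref{lmnum}(iii), this is false for large $m$. The bound on $m$ does not depend on $A$, $\wt Z$ or $\wt f$. This proves the claim.

\medskip
\emph{Step 6: the next center.}
Let $C$ be the subvariety given by the claim. Enlarge $A$ so that $C$ is defined over its fraction field. The closure of $C$ in $\wt P_i$ is proper over $A$. Its special fiber consists of points of multiplicity at least $e$ on $X_i$, so it is supported on $C_i$ by Lemma \ref{lmX}. If $C$ is a point, this closure is a section, and we take it as $\wt C_i$.

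If $C$ is a curve, it specializes to a cycle $\nu C_i$ with $\nu\geq1$. All the marked points have been lifted at this stage. The curve $C$ lies in no $\wt E_j$ with $1\leq j<i$, since $C_i\not\subset E_j$. We have $\wt E_0\cdot C=-\nu$, and $\wt E_j\cdot C=\nu$ for each marked point $C_j$ of the line $C_i$. So the image of $C$ in $\wt P_{1,\Omega}$ is an irreducible curve of degree $\nu$ in $\Pi_\Omega$, with multiplicity $\nu$ at the lifts of these points. This forces $\nu=1$. The closure of the image is thus a line of $\Pi$ which contains these lifts, and we take its strict transform as $\wt C_i$. Every marked point lies on a marked line, so this also gives (3) at the end of the induction.

In both cases, the strict transform of $\wt X_i$ in the blow-up of $\wt C_i$ lifts $X_{i+1}$. By Lemma \ref{lmX} and semicontinuity, it has no point of multiplicity at least $e$ above $\Sigma$. This gives (2) and completes the induction.
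\end{proof}

\section{Components of $\HH^{[n]}$ and of $\CC_d(M_n)$}

We now deduce the results stated in the introduction, by applying Theorem \ref{thmequi} to suitable configurations.

\begin{thm}\label{thmdom}
Every finitely generated field of characteristic zero embeds in the function field of an irreducible component of $\HH^{[n]}_\QQ$, for some $n$. Hence every irreducible variety over $\overline\QQ$ is dominated by an irreducible component of $\HH^{[n]}_{\overline\QQ}$, for some $n$.
\end{thm}

\begin{proof}
Let $\mathsf L$ be the field. We enlarge it by adjoining $\sqrt{t_j^3+1}$ for each element $t_j$ of a transcendence basis. An elliptic curve acquires no new point over a purely transcendental extension, and a field is algebraically closed in such an extension. So $\mathsf L$ now has the following property.
\begin{itemize}
\item[$(*)$] Every embedding of $\mathsf L$ in a purely transcendental extension of a field $\mathsf F$ has its image in $\mathsf F$.
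\end{itemize}

Let $k_0=\overline{\mathsf L}$, and let $R$ be a finitely generated subring with fraction field $\mathsf L$. Choose $\Theta$ by Lemma \ref{lmstaudt}, and then $f$ and $Z$ as in Theorem \ref{thmequi}. Put $n=\ell(Z)$, and let $H$ be any component of $\HH^{[n]}_\QQ$ containing $Z$.

Let $H'\to H$ be the vector bundle of pairs $(Z',f')$, where $f'$ is a polynomial of degree at most $\max(n,\deg f)$ vanishing on $Z'$. There are a ring $A$ and a morphism $\Spec A\to H'$ which lifts $(Z,f)$ and maps the generic point to the generic point. Let $(\wt Z,\wt f)$ be the corresponding pair. The ideal of a scheme of length $n$ is generated in degrees at most $n$. So by Bertini's theorem, $\wt X_\Omega$ is smooth outside $\wt Z_\Omega$, and $\Sigma$ is its whole singular locus.

By Theorem \ref{thmequi}(2), the center $\wt C_{i,\Omega}$ is then the whole locus of multiplicity at least $e_i$ of $\wt X_{i,\Omega}$. By induction on $i$, all the centers are defined over $\QQ(H')$. Hence the normalized coordinates $\wt a$ of the lifted points belong to $\QQ(H')$. The homomorphism $R\to A$ of Lemma \ref{lmstaudt} therefore takes its values in $\QQ(H')$. It is injective because it lifts the inclusion $R\subset k_0$. So $\mathsf L$ embeds in $\QQ(H')$, and in $\QQ(H)$ by $(*)$.

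For the second assertion, take for $\mathsf L$ the function field of a model of the variety over a number field, and extend scalars to $\overline\QQ$.
\end{proof}

\begin{coro}\label{corirr}
As $n$ varies, the schemes $\HH^{[n]}_{\overline\QQ}$ have components which are not rationally connected. The dimensions of the maximal rationally connected quotients of the components are unbounded, and so are their degrees of irrationality. The group $\mathrm{Gal}(\overline\QQ/\QQ)$ acts faithfully on the set of all components.
\end{coro}

\begin{proof}
A dominant map to an abelian variety factors through the maximal rationally connected quotient. This gives the first two assertions.

Let a component $H$ dominate a curve $V$, and let $H\dashrightarrow\PP^{\dim H}$ have degree $\delta$. The inverse image of a general line is a curve of gonality at most $\delta$ which dominates $V$. So $\delta$ is at least the gonality of $V$, which can be arbitrarily large.

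Finally, let $\mathsf L$ be a Galois number field contained in $\QQ(H)$, for a component $H$ over $\QQ$. The components of $H_{\overline\QQ}$ map equivariantly onto the set of embeddings of $\mathsf L$ in $\overline\QQ$. An automorphism which fixes one of these components is thus trivial on $\mathsf L$.
\end{proof}

\begin{thm}\label{thmlift}
For every prime $p$, some $\HH^{[n]}$ has an irreducible component lying entirely in characteristic $p$. There is a finite local algebra $\overline\FF_p[x,y,z]/I$ which has no finite flat lifting to any local domain of characteristic zero.
\end{thm}

\begin{proof}
Take $k_0=\overline\FF_p$ and $R=\FF_p$. Let $Z$ be the corresponding scheme, of length $n$. If $Z$ were in the closure of $\HH^{[n]}_\QQ$, it would have a lifting $\wt Z$ to some ring $A$. By flatness, $f$ would lift to the ideal of $\wt Z$. Theorem \ref{thmequi} and Lemma \ref{lmstaudt} would then give a homomorphism $\FF_p\to A$, which is absurd.

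So the complement of this closure is an open set which meets the fiber above $p$. This gives the first assertion. Take an $\overline\FF_p$-point of this open set. A disjoint union of liftable schemes is liftable, so one of its local factors also lies outside the closure of the characteristic zero fiber. A finite flat lifting of this algebra to a local domain could be embedded in $\A^3$ by lifting the three generators. So the domain cannot have characteristic zero.
\end{proof}

\begin{coro}\label{corcomm}
Let $d\geq3$. Theorem \ref{thmdom} and the first assertion of Theorem \ref{thmlift} hold for the Hilbert schemes of points of $\A^d$ and for the schemes $\CC_d(M_n)$. In particular, for every $p$, there are three commuting matrices over $\overline\FF_p$ which do not lift to commuting matrices over any local domain of characteristic zero.
\end{coro}

\begin{proof}
The subschemes of $\A^d$ whose algebra is generated by the first three coordinates form an open subscheme of the Hilbert scheme. It is a vector bundle over $\HH^{[n]}$. The commuting tuples equipped with a cyclic vector form an open subscheme of $\CC_d(M_n)\times\A^n$. It is the bundle of bases of the tautological bundle on the Hilbert scheme of $\A^d$, as in \cite{Na} and \cite[\S3]{BE}. So every component of $\HH^{[n]}$ is stably birational to a component of each of these schemes. We conclude by the two theorems, using $(*)$ for the first one.
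\end{proof}

\begin{rem}
The proof does not describe the general member of the components, and the lengths $n$ are very large. It also uses characteristic zero in Section \ref{secupper}. For this reason Theorem \ref{thmdom} is not proved here for fields of positive characteristic.
\end{rem}

\end{document}
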